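\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand\C{\mathbb C}
\newcommand\Ex{\mathbb E}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\Hn{\mathcal H_{\mathrm n}}
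\newcommand\Hp{\mathcal H_{\mathrm p}}
\newcommand\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\heading}[1]{\medskip\begin{center}{\sc #1}\end{center}}

\begin{document}

\title[Distance to a subnormal algebra]{Visible subspaces and the distance to a subnormal algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every subnormal tuple of operators on a separable Hilbert space is hyperreflexive, with a constant that depends neither on the tuple nor on its length. The same holds for every weak* closed space of operators with a commuting normal extension. In the pure case the estimate extends, with the same constant, to operators that are defined only on a subspace of finite codimension. It then yields two-sided estimates for the distance to the perturbations of the algebra by operators of a given rank, and by compact operators. This extension is formulated using the notion of visibility from the theory of pseudomultipliers.
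\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A non-selfadjoint algebra of operators is studied largely through its invariant subspaces. In good cases these subspaces determine the algebra. In the best cases they also measure how far an arbitrary operator is from belonging to it, as in Arveson's distance formula for nest algebras \cite{Arv}. This paper establishes an estimate of that kind for every algebra obtained by restricting commuting normal operators to an invariant subspace.

All our Hilbert spaces are complex and separable. A weak* closed unital algebra $\cS\subseteq B(\cH)$ is \emph{reflexive} if it contains every operator that leaves all its invariant subspaces invariant. It is \emph{hyperreflexive} if there is a constant $C$ such that
\begin{equation}\label{hyper}
\dist(X,\cS)\le C\sup_{\cM}\|P_{\cM^\perp}X|_{\cM}\|\quad\text{for all }X\in B(\cH),
\end{equation}
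where $\cM$ runs over the closed invariant subspaces of $\cS$. The second property is strictly stronger than the first \cite{KL}. Both terms are applied to a tuple of operators by way of the algebra that it generates. A tuple is \emph{subnormal} if it is the restriction of a commuting tuple of normal operators to a common invariant subspace.

Sarason \cite{Sar} showed that normal operators and the unilateral shift are reflexive. Olin and Thomson \cite{OT}, building on the work of Brown \cite{Brown}, did the same for every subnormal operator. Subnormal tuples have non-trivial invariant subspaces \cite{Yan}. They have been shown to be reflexive under various additional hypotheses by McCarthy \cite{McC}, Bercovici \cite{Be94}, Eschmeier \cite{E99,E06} and Didas \cite{Did}; these results cover commuting isometries, spherical isometries and tuples with rich spectrum in the ball.

The inequality \eqref{hyper} is known in fewer cases. It was proved by Rosenoer \cite{Ros} for normal operators, by Davidson \cite{Dav} for the shift, by Kli\'s and Ptak \cite{KP} for quasinormal operators, and by Fuller and Kennedy \cite{FK} for row isometries. Bercovici \cite{Be98} proved it for algebras with a strong approximate factorization property, of the kind enjoyed by the Bergman shift. There is a survey in \cite{Pt}. In the selfadjoint theory, a constant valid for all von Neumann algebras has recently been announced \cite{OAI}. These results leave the question: \emph{is every subnormal tuple hyperreflexive?} The obstacle is that a general tuple has no analytic model, and need offer neither the inner functions of the Hardy space nor the factorization property of the Bergman space. We shall show that the answer is nevertheless yes.

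We also extend the estimate to a setting taken from Agler, Lykova and Young \cite{ALY}. They allow a multiplication operator to be defined only on a subspace, and read eigenvalue equations and invariance for its adjoint modulo the complementary \emph{singular space}. They use this device to classify singularities of functions, and do not consider distance estimates. Their way of obtaining eigenvectors modulo the singular space, by applying a resolvent to singular vectors, resembles the Cauchy transform argument that supplies our invariant subspaces. Their notion of invariance modulo the singular space leads to a form of \eqref{hyper} which is stronger than hyperreflexivity. The next section states the results and explains the plan of the proof.

\section{Overview of the paper}\label{overview}

Let $\cE$ be a closed subspace of finite codimension in $\cH$ and let $X:\cE\to\cH$ be a bounded operator. As in \cite{ALY}, we call $\cE$ the \emph{regular space} and $\cE^\perp=\cH\ominus\cE$ the \emph{singular space}. We say that $X$ \emph{sees} a closed subspace $\cV$ of $\cH$ if
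\[
X^*\cV\subseteq\cV+\cE^\perp,\qquad\text{or equivalently,}\qquad X(\cE\cap\cV^\perp)\subseteq\cV^\perp .
\]
For pseudomultipliers this is the criterion in \cite[Section 8]{ALY}. Two examples in the Hardy space $H^2$, with reproducing kernels $k_\lambda$, show what is at stake.

\begin{example}\label{ex1} \emph{A pole.}
Let $\cE=zH^2$ and $Xf=f/z$. Then $X$ sees $\C k_\lambda$ for $\lambda\ne0$. It does not see $\C k_0$, since $Xz=1$. Thus the pole is detected by a subspace which every multiplier sees.
\end{example}

\begin{example}\label{ex2} \emph{Kernels do not suffice.}
Let $\cE=H^2$ and $Xf=f(0)z^N$. Then
\[
\|X^*k_\lambda\|/\|k_\lambda\|=|\lambda|^N(1-|\lambda|^2)^{1/2}\le (N+1)^{-1/2},
\]
so that for large $N$ the operator $X$ very nearly sees every $\C k_\lambda$. However, if $h\in H^\infty$ and $d=\|X-M_h\|$, then testing on $1$ and $z$ gives $\|z^N-h\|\le d$ and $\|h\|\le d$ in $H^2$. Hence $d\ge\frac12$. A distance estimate must therefore involve larger subspaces.
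\end{example}

\heading{2.1. The failure to see}

\begin{definition}
For a linear space $\cS\subseteq B(\cH)$ and a bounded operator $X:\cE\to\cH$, let
\[
\beta(X,\cS)=\sup\{|\ip{Xx}{y}|:\ x\in\cE,\ y\in\cH,\ \|x\|\le1,\ \|y\|\le1,\ y\perp\cS x\}.
\]
\end{definition}

Clearly $\beta(X,\cS)\le\dist(X,\cS|_\cE)$. If $\cS$ is a unital algebra, then
\[
\beta(X,\cS)=\sup_\cM\|P_{\cM^\perp}X|_{\cE\cap\cM}\|,
\]
the supremum being over its closed invariant subspaces. So $\beta$ measures the failure of $X$ to see the subspaces $\cM^\perp$, which are the ones seen by all members of $\cS$. When $\cE=\cH$ it is the supremum in \eqref{hyper}.

\heading{2.2. The distance estimate}

\begin{definition}
A linear space $\cS\subseteq B(\cH)$ is \emph{subnormal} if there is an abelian von Neumann algebra $\cN$, on a Hilbert space $\cK\supseteq\cH$, such that each member of $\cS$ is the restriction of a member of $\cN$. It is \emph{pure} if no non-zero closed subspace of $\cH$ reduces all its members to normal operators.
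\end{definition}

The following statement will be proved as Theorem \ref{main}.

\begin{theorem}\label{mainintro}
There is an absolute constant $C$ such that, for every weak* closed subnormal space $\cS\subseteq B(\cH)$ and every $X\in B(\cH)$,
\[
\dist(X,\cS)\le C\beta(X,\cS).
\]
In particular, every subnormal tuple is hyperreflexive with constant at most $C$.
\end{theorem}

No assumption is made on the spectrum, the multiplicity or the number of generators. For instance, the theorem applies to the coordinate functions acting on the closure of the polynomials in $L^2(\mu)$, for any compactly supported measure $\mu$ on $\C^n$. Reflexivity is the special case $\beta(X,\cS)=0$. The proof gives $C=10^{15}$; we have not tried to find the best constant.

\heading{2.3. Singular spaces}

In Theorem \ref{singular} we show that in the pure case a singular space costs nothing, however large its finite dimension.

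\begin{theorem}\label{singularintro}
Let $\cS\subseteq B(\cH)$ be weak* closed, subnormal and pure. For every closed subspace $\cE$ of finite codimension in $\cH$ and every bounded operator $X:\cE\to\cH$,
\[
\dist(X,\cS|_\cE)\le C\beta(X,\cS),
\]
with the same constant $C$.
\end{theorem}

Corollary \ref{rank} deduces a two-sided estimate for the distance from an operator to the perturbations of $\cS$ of rank at most $k$, with constants independent of $k$.

\begin{example} \emph{Purity cannot simply be omitted.}
Let $\mu$ be the uniform probability on the $n$th roots of unity, $n\ge2$. Let $\cS=L^\infty(\mu)$ act on $L^2(\mu)$, let $\cE$ be spanned by $1$ and $z$, and let $X(a+bz)=a$. A unit vector in $\cE$ vanishes at no more than one point, so $\beta(X,\cS)\le n^{-1/2}$. The argument of Example \ref{ex2} shows that $\dist(X,\cS|_\cE)\ge\frac12$.
\end{example}

\heading{2.4. Remote subspaces and factorization}

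In $H^2$, the invariant subspace $z^NH^2$ is nearly orthogonal to any prescribed finite set when $N$ is large, and yet it carries a complete copy of the shift. We think of such a subspace as \emph{remote}. In Sections \ref{visible} and \ref{remote} we use visible vectors to show that every pure subnormal algebra has remote invariant subspaces.

In Sections \ref{dominating} and \ref{factor} we use remote vectors to correct a pair $x,y$ for which $y$ is nearly orthogonal to $\cS x$ into a pair for which the orthogonality is exact. For the full algebra of multipliers $\cA\supseteq\cS$ of a pure space, the outcome is the inequality
\[
|\ip{Xx}{y}|\le\kappa\,\beta(X,\cA)\|x\|\|y\|+\kappa\|X\|\sup\{|\ip{hx}{y}|:h\in\cA,\ \|h\|\le1\},
\]
with $\kappa$ an absolute constant. What matters is that the error term is \emph{linear} in the last supremum. In Section \ref{distance} this allows us to replace a sum of vector functionals by a single random one, at a cost independent of the number of terms.

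\section{Multipliers and the pure part}\label{setup}

We begin by representing a subnormal space $\cS$ by functions. Replace $\cN$ by the von Neumann algebra generated by those of its members which leave $\cH$ invariant. By spectral multiplicity theory we may then suppose that $\cN=L^\infty(\mu)$ for a finite measure $\mu$ on a set $\Omega$, and that $\cH$ is a closed subspace of $L^2(\mu;\ell^2)$. The weak* closed unital algebra
\[
\cA=\{h\in L^\infty(\mu):h\cH\subseteq\cH\}
\]
is the algebra of \emph{multipliers} of $\cH$, and the members of $\cS$ are multiplications by elements of $\cA$.

For $x,y\in L^2(\mu;\ell^2)$ we write $|x|$ for the pointwise norm and $x\cdot y\in L^1(\mu)$ for the pointwise inner product. Sets are identified modulo null sets, and integrals are with respect to $\mu$ unless another measure is shown. The support of $x$ is $\{x\neq0\}$. The support of a closed subspace $\cM$ is the union of the supports of the vectors in an orthonormal basis; every member of $\cM$ vanishes off this set.

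After discarding the complement of $\supp\cH$, we may and do assume throughout that
\begin{equation}\label{standing}
\supp\cH=\Omega,\qquad \cA\cup\overline{\cA}\text{ generates the von Neumann algebra }L^\infty(\mu),
\end{equation}
where the bar denotes complex conjugation. \emph{Invariant} will mean closed and invariant under $\cA$.

\begin{lemma}\label{supports}
In any closed subspace $\cM$ of $\cH$, the vectors whose support is $\supp\cM$ form a dense set.
\end{lemma}

\begin{proof}
Let $(e_n)$ be an orthonormal basis of $\cM$ and let $x=\sum2^{-n}\gamma_ne_n$, where the $\gamma_n$ are independent standard complex Gaussian variables. At almost every point of $\supp\cM$, the value of $x$ is almost surely non-zero. By Fubini's theorem, $\supp x=\supp\cM$ for some choice of the $\gamma_n$. For $y\in\cM$, the sets $\{y+ax=0\}\cap\supp\cM$, $a\in\C$, are pairwise disjoint. Hence all but countably many of them are null, and we may let $a\to0$ through the remaining values.
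\end{proof}

\begin{lemma}\label{isometry}
The map $h\mapsto M_h$ is an isometry and a weak* homeomorphism of $\cA$ onto a weak* closed subalgebra of $B(\cH)$.
\end{lemma}

\begin{proof}
For $x\in\cH$ and every $n$ we have $\int|h|^{2n}|x|^2\le\|M_h\|^{2n}\|x\|^2$. So $|h|\le\|M_h\|$ on $\supp x$, and the map is isometric by \eqref{standing}. It is weak* continuous, and the Krein--\v Smulian theorem gives the rest.
\end{proof}

Accordingly we identify $h$ with $M_h$. The predual $\cA_*$ is a quotient of $L^1(\mu)$, and $[f]$ will denote the class of $f$, that is, the functional $h\mapsto\int hf$. Thus
\[
[x\cdot y](h)=\ip{hx}{y}\qquad\text{and}\qquad|\ip xy|\le\|[x\cdot y]\|\le\|x\|\|y\|.
\]
The condition $y\perp\cA x$ says that $[x\cdot y]=0$. Note also that
\begin{equation}\label{far}
\|[u\cdot y]\|\le\|u\|\,\|P_\cM y\|\quad\text{if $\cM$ is invariant and }u\in\cM.
\end{equation}

\begin{definition}
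The \emph{normal part} of $\cH$ is $\Hn=\{x\in\cH:L^\infty(\mu)x\subseteq\cH\}$, and the \emph{pure part} is $\Hp=\cH\ominus\Hn$. We say that $\cH$ is \emph{nowhere normal} if $\supp\Hp=\Omega$.
\end{definition}

The space $\Hn$ is closed and stable under $L^\infty(\mu)$, so $\Hp$ is invariant. If $\cS$ is pure then $\Hn=\{0\}$, and so $\cH$ is nowhere normal.

\begin{lemma}\label{pure}
If $x\in\Hp$ and $\bar hx\in\cH$ for all $h\in\cA$, then $x=0$.
\end{lemma}

\begin{proof}
The space $\{g\in L^\infty(\mu):gx\in\cH\}$ is weak* closed and contains $k\bar h$ for all $h,k\in\cA$. These products span a unital $*$-algebra, which is weak* dense by \eqref{standing}. Hence $x\in\Hn\cap\Hp$.
\end{proof}

\section{Visible vectors}\label{visible}

According to \cite[Lemma 5.1]{ALY}, a pseudomultiplier sees a vector with a given value when that vector is an eigenvector of the adjoint modulo the singular space. In the proof of \cite[Theorem 7.2]{ALY} such vectors are produced by applying the resolvent, at points far from the spectrum, to singular vectors. We shall need the resolvent at points \emph{of} the spectrum. This is possible if $L^2$ is replaced by the pair $L^3$, $L^{3/2}$. That device is due to Brennan \cite{Bren} and Thomson \cite{Th}, and was applied to subalgebras of $L^\infty$ by Trent \cite{Tr}.

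Throughout this section $x$ is a unit vector in $\Hp$ and $\nu$ is the probability measure $|x|^2\mu$. The role of regular space is played by the closure $\cG$ of $\cA$ in $L^3(\nu)$. The corresponding singular space, which now has no restriction on its dimension, is
\[
\cG^\perp=\Big\{s\in L^{3/2}(\nu):\int us\,d\nu=0\text{ for all }u\in\cG\Big\}.
\]
Since $\|ux\|\le\|u\|_{L^3(\nu)}$, the vector $ux$ lies in the closure of $\cA x$, and so in $\Hp$, for every $u\in\cG$.

\begin{definition}
A multiplier $h$ \emph{sees} $\psi\in L^{3/2}(\nu)$ \emph{with value} $a\in\C$ if $h\psi=a\psi+s$ for some $s\in\cG^\perp$.
\end{definition}

Let $\cF$ be the set of $k\in\cA$ which are non-zero $\nu$-almost everywhere, and let $\cG_k$ be the closure of $k\cA$ in $L^3(\nu)$. The set $\cF$ contains $1$ and is closed under multiplication, and $\cG_{kl}\subseteq\cG_k\cap\cG_l$. If $h$ sees $\psi$ with value $a$, then $\psi$ annihilates $\cG_{h-a}$.

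\begin{lemma}\label{resolvent}
Let $h\in\cA$ and $s\in\cG^\perp$. For almost every $a\in\C$ with respect to area, $h-a\in\cF$, the function $s/(h-a)$ belongs to $L^{3/2}(\nu)$, and $h$ sees it with value $a$.
\end{lemma}

\begin{proof}
The set $\{h=a\}$ has positive measure for at most countably many $a$. The area integral of $|z-a|^{-3/2}$ over a disc $\{|a|\le R\}$ is bounded uniformly in $z$. By Tonelli's theorem, $\int|s|^{3/2}|h-a|^{-3/2}d\nu$ is therefore finite for almost every $a$. The last assertion is immediate.
\end{proof}

There are enough of these visible vectors to separate the points of $\cG$.

\begin{proposition}\label{separate}
The intersection of the spaces $\cG_k$, $k\in\cF$, is $\{0\}$.
\end{proposition}

\begin{proof}
Let $u$ lie in the intersection, and let $h\in\cA$ and $s\in\cG^\perp$. By Lemma \ref{resolvent},
\[
\int\frac{us}{h-a}\,d\nu=0\quad\text{for almost every }a\in\C.
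\]
The left side is the Cauchy transform of the image under $h$ of the finite measure $us\,\nu$. A compactly supported measure whose Cauchy transform vanishes almost everywhere is zero (see \cite[Chapter V]{Con}). In particular $\int\bar hus\,d\nu=0$. As $s$ is arbitrary, $\bar hu\in\cG$, and so $\bar h\,ux\in\cH$. This holds for all $h\in\cA$, and $ux\in\Hp$. By Lemma \ref{pure}, $ux=0$, that is, $u=0$ in $L^3(\nu)$.
\end{proof}

\begin{corollary}\label{nearone}
For every $\delta>0$ there exist $k\in\cF$ and $\psi\in L^{3/2}(\nu)$, of norm at most $\delta$, such that $1-\psi$ annihilates $\cG_k$.
\end{corollary}

\begin{proof}
The sets
\[
B_k=\Big\{u\in\cG_k:\|u\|_{L^3(\nu)}\le1,\ \re\int u\,d\nu\ge\delta\Big\},\qquad k\in\cF,
\]
are weakly compact and satisfy $B_{kl}\subseteq B_k\cap B_l$. Their intersection is empty by Proposition \ref{separate}, so one of them is empty. For that $k$, the functional $u\mapsto\int u\,d\nu$ has norm at most $\delta$ on $\cG_k$. Let $\psi$ represent a norm-preserving extension of it.
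\end{proof}

\section{Remote subspaces}\label{remote}

We now return from $L^3$ to Hilbert space, by means of the extremal problem used by Thomson \cite{Th}. The additional point is that the solution is stable: a functional near $1$ has an extremal function near $1$.

\begin{lemma}\label{onevector}
Let $x\in\Hp$ and $\eps>0$. The closure of $\cA x$ contains an invariant subspace $\cM$ such that
\[
\|P_\cM x\|\le\eps\quad\text{and}\quad\mu(\supp x\setminus\supp\cM)\le\eps .
\]
\end{lemma}

\begin{proof}
We may suppose that $\|x\|=1$, and use the notation of Section \ref{visible}. For $\delta>0$, choose $k$ and $\psi$ by Corollary \ref{nearone}. The functional
\[
g\mapsto\tfrac13\int|g|^3d\nu-\re\int g(1-\psi)\,d\nu
\]
is continuous, convex and coercive on the reflexive space $\cG$. Let $g$ minimize it. On differentiating in the directions $u$ and $iu$, we obtain
\begin{equation}\label{euler}
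\int u\,|g|\bar g\,d\nu=\int u(1-\psi)\,d\nu\quad\text{for all }u\in\cG.
\end{equation}
For any complex number $z$,
\[
\re\big((z-1)(|z|\bar z-1)\big)=\tfrac12(|z|+1)\big(|z-1|^2+(|z|-1)^2\big)\ge\tfrac12|z-1|^3 .
\]
The choice $u=g-1$ in \eqref{euler} therefore gives
\[
\tfrac12\|g-1\|_{L^3(\nu)}^3\le-\re\int(g-1)\psi\,d\nu\le\delta\|g-1\|_{L^3(\nu)},
\]
so that $\|g-1\|_{L^3(\nu)}\le\sqrt{2\delta}$.

Let $\cM$ be the closure of $\cA kgx$. Let $\theta=g/|g|$, with $\theta=1$ where $g=0$, and let $w=\theta gx\in L^2(\mu;\ell^2)$. For $h\in\cA$, equation \eqref{euler} shows that
\[
\ip{hkgx}{w}=\int hk\,|g|\bar g\,d\nu=\int hk(1-\psi)\,d\nu=0 .
\]
Thus $w\perp\cM$. Since $|\theta-g|=\big|1-|g|\big|\le|g-1|$, we have
\[
|\theta g-1|\le|g-1|+|\theta-1|\le3|g-1|.
\]
Hence $\|P_\cM x\|\le\|x-w\|\le3\sqrt{2\delta}$.

Finally, $\supp x\setminus\supp\cM$ is contained in $\{g=0\}$, whose $\nu$-measure is at most $(2\delta)^{3/2}$. On $\supp x$ the finite measure $\mu$ is absolutely continuous with respect to $\nu$. So both conclusions hold if $\delta$ is small enough.
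\end{proof}

\begin{theorem}\label{remotethm}
Let $Y$ be a finite subset of $\cH$ and let $\eps>0$. There is an invariant subspace $\cM\subseteq\Hp$ such that
\[
\|P_\cM y\|\le\eps\ \text{ for all }y\in Y\quad\text{and}\quad\mu(\supp\Hp\setminus\supp\cM)\le\eps .
\]
\end{theorem}

\begin{proof}
Let $\cL\subseteq\Hp$ be invariant, let $y\in\cH$ and let $\delta>0$. By Lemma \ref{supports} there is $x\in\cL$ with $\supp x=\supp\cL$ and $\|x-P_\cL y\|\le\delta$. Lemma \ref{onevector} then provides an invariant subspace $\cL'\subseteq\cL$ with $\|P_{\cL'}x\|\le\delta$ and $\mu(\supp\cL\setminus\supp\cL')\le\delta$. We have
\[
\|P_{\cL'}y\|=\|P_{\cL'}P_\cL y\|\le2\delta .
\]
Start from $\cL=\Hp$ and perform this step once for each $y\in Y$, with $\delta$ sufficiently small. The subspaces decrease, so each step preserves the earlier estimates.
\end{proof}

\section{Dominating vectors}\label{dominating}

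Our next aim is to show that a single remote vector can represent a whole Hilbert space of functionals. We first sweep a given density onto an arbitrary invariant subspace. The use of powers in the proof is an old device in the theory of subnormal operators; compare \cite{Bram}.

\begin{lemma}\label{sweep}
Let $\cM$ be invariant and let $\eps>0$. Let $\sigma\ge0$ vanish off $\supp\cM$ and satisfy $\int\sigma\le1$. There exist $u_1,\dots,u_m\in\cM$ and a function $e\ge0$ such that $\sum\|u_j\|^2\le1$, $\int e\le\eps$ and
\[
\int|h|^2\sigma\le\int|h|^2\Big(\sum_j|u_j|^2+e\Big)\quad\text{for all }h\in\cA.
\]
\end{lemma}

\begin{proof}
We work in the real $L^1$ space of $\supp\cM$. Let $\cT$ be the convex set of finite sums $\sum|u_j|^2$ with $u_j\in\cM$ and $\sum\|u_j\|^2\le1$. Let $\cC$ be the convex cone of those $c$ for which $\int|h|^2c\ge0$ for all $h\in\cA$. It suffices to prove that $\sigma$ lies in the norm closure of $\cT-\cC$, for then we can take $e$ to be the modulus of the error.

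Suppose not. By the Hahn--Banach theorem there is a bounded real function $\varphi$ such that
\[
\int\varphi c\ge0\ \text{ for all }c\in\cC,\qquad 0\le b:=\sup_{\tau\in\cT}\int\varphi\tau<\int\varphi\sigma .
\]
The cone $\cC$ contains all non-negative functions, so $\varphi\ge0$. If $c\in\cC$ and $h\in\cA$, then $|h|^2c\in\cC$, and so $\int|h|^2\varphi c\ge0$. Thus $\varphi\,\cC\subseteq\cC$.

Let $u\in\cM$. Since $hu\in\cM$ for all $h\in\cA$, the definition of $b$ shows that $(b-\varphi)|u|^2\in\cC$. Hence $\varphi^n(b-\varphi)|u|^2\in\cC$ for all $n\geq0$, and this function has non-negative integral. By induction, $\int\varphi^n|u|^2\le b^n\|u\|^2$ for all $n$. It follows that $\varphi\le b$ on $\supp u$, and so on $\supp\cM$. Then $\int\varphi\sigma\le b$, a contradiction.
\end{proof}

To combine the $u_j$ into one vector we use a standard small-ball estimate.

\begin{lemma}\label{gauss}
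Let $b,b_1,\dots,b_m\in\ell^2$ and $s=\sum|b_j|^2$. Let $\gamma_1,\dots,\gamma_m$ be independent standard complex Gaussian variables. For $\theta>0$, the probability that $|b+\sum\gamma_jb_j|^2<\theta s$ is at most $3\theta$.
\end{lemma}

\begin{proof}
We may assume that $s>0$. By the singular value decomposition and the unitary invariance of the Gaussian distribution, we may also assume that the $b_j$ are mutually orthogonal. For $a\in\C$, $\lambda\ge0$ and $r>0$,
\[
\Ex\exp\big(-r|a+\sqrt\lambda\,\gamma_1|^2\big)=\frac1{1+r\lambda}\exp\Big(\frac{-r|a|^2}{1+r\lambda}\Big)\le\frac1{1+r\lambda}.
\]
Hence
\[
\Ex\exp\Big(-r\big|b+\sum\gamma_jb_j\big|^2\Big)\le\prod_j(1+r|b_j|^2)^{-1}\le(1+rs)^{-1}.
\]
Take $r=1/(\theta s)$ and apply Markov's inequality.
\end{proof}

We write $\|\cdot\|_\sigma$ for the norm of $L^2(\sigma\mu)$.

\begin{proposition}\label{dominate}
Suppose that $\cH$ is nowhere normal and that $\cE$ is closed and of finite codimension in $\cH$. Let $x\in\cH$, let $Y\subset\cH$ be finite, let $\sigma\ge0$ satisfy $\int\sigma\le1$, and let $t,\eta,\delta>0$. There exist $v\in\cE$ and a conjugate-linear map $W:L^2(\sigma\mu)\to\cH$ such that
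\begin{enumerate}
\item[\rm(i)] $\|v\|\le2t$, and $\|[v\cdot y]\|\le\delta$ for all $y\in Y$;
\item[\rm(ii)] $\|W\psi\|\le\dfrac4{\eta t}\|\psi\|_\sigma$ for all $\psi$;
\item[\rm(iii)] $\|[\psi\sigma]-[(x+v)\cdot W\psi]\|\le\eta\|\psi\|_\sigma$ for all $\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\eps>0$ so that $\eps\le\eta^2/8$ and $2t\eps(1+\|y\|)\le\delta$ for all $y\in Y$. Let $Q$ be the orthogonal projection of $\cH$ onto $\cE$. Apply Theorem \ref{remotethm}, with a small enough tolerance, to the union of $Y$ and an orthonormal basis of $\cE^\perp$. We obtain an invariant subspace $\cM$ such that
\[
\int_{\Omega\setminus\supp\cM}\sigma\le\eps,\qquad\|P_\cM y\|\le\eps\ \ (y\in Y),\qquad\|u-Qu\|\le\eps\|u\|\ \ (u\in\cM).
\]
Apply Lemma \ref{sweep} to the restriction of $\sigma$ to $\supp\cM$, obtaining $u_1,\dots,u_m$, and put $\tau=\sum|Qu_j|^2$. Then $\int\tau\le1$, and $\tau$ differs from $\sum|u_j|^2$ by at most $2\eps$ in $L^1(\mu)$. So there is $e_1\ge0$, with $\int e_1\le4\eps\le\eta^2/2$, such that
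\begin{equation}\label{dom1}
\int|h|^2\sigma\le\int|h|^2(\tau+e_1)\quad\text{for all }h\in\cA.
\end{equation}

Let $\lambda=4/(\eta t)$, and consider the random vectors $u=t\sum\gamma_ju_j$ and $v=Qu$. Let $e_2$ equal $\tau$ on the set $\{\lambda^2|x+v|^2<\tau\}$ and $0$ elsewhere. Lemma \ref{gauss}, applied at each point with $s=t^2\tau$ and $\theta=\eta^2/16$, shows that $\Ex\int e_2\le3\eta^2/16$. Also $\Ex\|u\|^2\le t^2$. Thus the events $\int e_2>\eta^2/2$ and $\|u\|>2t$ have probabilities at most $\frac38$ and $\frac14$. Fix an outcome for which neither occurs. Then $\|v\|\le2t$, and by \eqref{far}, for $y\in Y$,
\[
\|[v\cdot y]\|\le\|[u\cdot y]\|+\|u-v\|\|y\|\le2t\eps(1+\|y\|)\le\delta .
\]
This proves (i).

Put $e=e_1+e_2$, so that $\int e\le\eta^2$. Since $\tau\le\lambda^2|x+v|^2+e_2$, inequality \eqref{dom1} yields
\[
\|h\|_\sigma^2\le\lambda^2\|h(x+v)\|^2+\int|h|^2e\quad\text{for all }h\in\cA.
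\]
Hence there is a contraction $R:\cH\oplus L^2(\mu)\to L^2(\sigma\mu)$ which maps $(\lambda h(x+v),h\sqrt e)$ to $h$ for every $h\in\cA$. Write $R^*\bar\psi=(w',w'')$ and define $W\psi=\lambda w'$. Then (ii) holds, and
\[
\int h\psi\sigma=\ip{h(x+v)}{W\psi}+\int h\sqrt e\,\overline{w''}.
\]
The last term has modulus at most $\eta\|h\|_\infty\|\psi\|_\sigma$, which proves (iii).
\end{proof}

\section{Factorization of functionals}\label{factor}

In this section $\cH$ is nowhere normal and $\cE$ is a closed subspace of finite codimension. We pass from approximate to exact factorization by successive corrections, in the manner of \cite{Brown,OT}. Because the corrections to the first vector are remote, we keep control of the changes in both vectors.

\begin{theorem}\label{correct}
Let $x,y,z\in\cH$, let $L\in\cA_*$, and put $\eps=\|L-[x\cdot y]\|$. For any $t,\delta>0$ there exist $v\in\cE$ and $w\in\cH$ such that
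\[
L=[(x+v)\cdot(y+w)],\qquad\|v\|\le4t,\qquad\|w\|\le256\,\eps/t,\qquad|\ip vz|\le\delta .
\]
\end{theorem}

\begin{proof}
We may assume that $\eps>0$. Let $\eps_n=4^{-n}\eps$ and $t_n=2^{-n}t$, and start from $x_0=x$, $y_0=y$. Suppose that $\|L-[x_n\cdot y_n]\|\le\eps_n$. Choose $f\in L^1(\mu)$ with $[f]=L-[x_n\cdot y_n]$ and $\int|f|\le2\eps_n$. Write $f=\psi\sigma$, where $\sigma=|f|/(2\eps_n)$ and $|\psi|=2\eps_n$. Then $\int\sigma\le1$ and $\|\psi\|_\sigma\le2\eps_n$.

Apply Proposition \ref{dominate} to $x_n$, $Y=\{y_n,z\}$, $\sigma$ and $t_n$, with $\eta=\frac1{16}$. We obtain $v_n\in\cE$ and $w_n=W\psi$ such that
\begin{gather*}
\|v_n\|\le2^{1-n}t,\qquad\|w_n\|\le128\cdot2^{-n}\eps/t,\qquad|\ip{v_n}z|\le2^{-n-1}\delta,\\
\|[v_n\cdot y_n]\|\le\eps_n/8,\qquad\|[f]-[(x_n+v_n)\cdot w_n]\|\le\eps_n/8 .
\end{gather*}
Set $x_{n+1}=x_n+v_n$ and $y_{n+1}=y_n+w_n$. Then
\[
L-[x_{n+1}\cdot y_{n+1}]=[f]-[(x_n+v_n)\cdot w_n]-[v_n\cdot y_n]
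\]
has norm at most $\eps_{n+1}$, and the induction continues. The vectors $v=\sum v_n$ and $w=\sum w_n$ have the required properties.
\end{proof}

\begin{corollary}\label{A1}
Every $L\in\cA_*$ has the form $[x\cdot y]$, with $x\in\cE$, $y\in\cH$ and $\|x\|\|y\|\le1024\|L\|$. The space $\cA|_\cE$ is weak* closed in $B(\cE,\cH)$.
\end{corollary}

\begin{proof}
For the first statement take $x=y=0$ in Theorem \ref{correct}. It implies that $\|h\|_\infty\le1024\|h|_\cE\|$ for $h\in\cA$. The restriction map is thus weak* continuous and bounded below, so it has weak* closed range.
\end{proof}

We can now prove the linear estimate announced in the overview. Let $\kappa=1285$.

\begin{proposition}\label{linear}
For every bounded operator $X:\cE\to\cH$ and all $x\in\cE$ and $y\in\cH$,
\[
|\ip{Xx}y|\le\kappa\,\beta(X,\cA)\|x\|\|y\|+\kappa\|X\|\,\|[x\cdot y]\|.
\]
\end{proposition}

\begin{proof}
Assume that $x\ne0$ and let $\eps=\|[x\cdot y]\|$. Apply Theorem \ref{correct} with $L=0$, $t=\|x\|$ and $z=X^*y$. Then $x+v\in\cE$, $y+w\perp\cA(x+v)$, and
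\[
\|x+v\|\le5\|x\|,\qquad\|w\|\le256\,\eps/\|x\|\le256\|y\|.
\]
In the identity
\[
\ip{Xx}y=\ip{X(x+v)}{y+w}-\ip v{X^*y}-\ip{X(x+v)}w ,
\]
the three terms on the right have moduli at most $1285\,\beta(X,\cA)\|x\|\|y\|$, $\delta$ and $1280\|X\|\eps$. Let $\delta\to0$.
\end{proof}

\section{The distance estimate}\label{distance}

By duality, the distance to $\cA$ is computed by sums of vector functionals which annihilate $\cA$, whereas $\beta$ involves single ones. We shall merge the terms of a sum by means of random phases, and cancel the cross terms with one remote vector. The idea of cancelling a functional by adding a nearly orthogonal pair of vectors comes from Bercovici \cite{Be98}.

\begin{proposition}\label{core}
Suppose that $\cH$ is nowhere normal and that $\cE$ is closed and of finite codimension. For every bounded operator $X:\cE\to\cH$,
\[
\dist(X,\cA|_\cE)\le C_0\,\beta(X,\cA),\qquad\text{where }C_0=260\kappa^3 .
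\]
\end{proposition}

\begin{proof}
Write $\beta=\beta(X,\cA)$. Since $\cA|_\cE$ is weak* closed, trace duality shows that $\dist(X,\cA|_\cE)$ is the supremum of $|\sum_i\ip{Xx_i}{y_i}|$ over all sequences $x_i\in\cE$, $y_i\in\cH$ such that
\[
\sum_i\|x_i\|^2\le1,\qquad\sum_i\|y_i\|^2\le1,\qquad\sum_i[x_i\cdot y_i]=0 .
\]
Fix such sequences and a positive integer $m$. In the following sums all indices are at most $m$. Let
\[
f_m=\sum_ix_i\cdot y_i,\qquad\sigma=\sum_i|x_i|^2 ,
\]
and note that $\|[f_m]\|\to0$ as $m\to\infty$.

Let $\zeta_1,\dots,\zeta_m$ be independent and uniformly distributed on the unit circle. Put $x_\zeta=\sum\zeta_ix_i$ and $y_\zeta=\sum\zeta_iy_i$. Then $\Ex\|x_\zeta\|^2\le1$, $\Ex\|y_\zeta\|^2\le1$, and
\[
x_\zeta\cdot y_\zeta=f_m+\psi_\zeta\sigma,\qquad\text{where }\ \psi_\zeta=\sum_{i\ne j}\zeta_i\bar\zeta_j\,\frac{x_i\cdot y_j}\sigma
\]
and the quotients are taken to be $0$ where $\sigma=0$. The variables $\zeta_i\bar\zeta_j$, $i\ne j$, are orthonormal. Hence
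\begin{equation}\label{crossterms}
\Ex\|\psi_\zeta\|_\sigma^2=\sum_{i\ne j}\int\frac{|x_i\cdot y_j|^2}\sigma\le\sum_j\int\frac{\sum_i|x_i|^2}{\sigma}\,|y_j|^2\le1 .
\end{equation}

Let $\eta=1/(4\kappa)$, $t=4/\eta^2=64\kappa^2$ and $\delta>0$. Apply Proposition \ref{dominate} with $x=0$ and $Y=\{y_1,\dots,y_m\}$. The resulting $v$ and $W$ do not depend on $\zeta$, and $\|W\|\le\eta$. Define
\[
w_\zeta=W\psi_\zeta,\qquad\tilde x=x_\zeta+v\in\cE,\qquad\tilde y=y_\zeta-w_\zeta .
\]
By \eqref{crossterms}, $\Ex\|w_\zeta\|^2\le\eta^2$. Therefore
\begin{equation}\label{size}
\Ex\big(\|\tilde x\|\|\tilde y\|\big)\le(1+2t)(1+\eta)\le130\kappa^2 .
\end{equation}
Next,
\[
[\tilde x\cdot\tilde y]=[f_m]+\big([\psi_\zeta\sigma]-[v\cdot w_\zeta]\big)+[v\cdot y_\zeta]-[x_\zeta\cdot w_\zeta],
\]
and so, by Proposition \ref{dominate} and \eqref{crossterms},
\begin{equation}\label{defect}
\Ex\|[\tilde x\cdot\tilde y]\|\le\|[f_m]\|+\eta+m\delta+\eta .
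\end{equation}

The vector $w_\zeta$ is a combination of the monomials $\bar\zeta_i\zeta_j$, $i\ne j$, with constant coefficients. Thus $\ip{Xv}{y_\zeta}$, $\ip{Xv}{w_\zeta}$ and $\ip{Xx_\zeta}{w_\zeta}$ are combinations of $\bar\zeta_j$, of $\zeta_i\bar\zeta_j$ with $i\ne j$, and of $\zeta_l\zeta_i\bar\zeta_j$ respectively. All of these have mean zero. Consequently
\[
\Ex\ip{X\tilde x}{\tilde y}=\Ex\ip{Xx_\zeta}{y_\zeta}=\sum_{i\le m}\ip{Xx_i}{y_i}.
\]
Apply Proposition \ref{linear} to $\tilde x$ and $\tilde y$ and take expectations. By \eqref{size} and \eqref{defect},
\[
\Big|\sum_{i\le m}\ip{Xx_i}{y_i}\Big|\le130\kappa^3\beta+\kappa\|X\|\big(\|[f_m]\|+2\eta+m\delta\big).
\]
Let $\delta\to0$ and then $m\to\infty$. We conclude that
\[
\dist(X,\cA|_\cE)\le130\kappa^3\beta+\tfrac12\|X\|.
\]
Replacing $X$ by $X-h|_\cE$, where $h\in\cA$, changes neither the distance nor $\beta$. On taking the infimum over $h$ we may therefore replace $\|X\|$ by $\dist(X,\cA|_\cE)$, and the result follows.
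\end{proof}

The passage from $\cA$ to its subspaces is an argument of Kraus and Larson \cite{KL} and Davidson \cite{Dav}. We include it because our operators are only partially defined.

\begin{lemma}\label{transfer}
Let $\cE$ be a closed subspace of finite codimension in $\cH$. Suppose that
\begin{enumerate}
\item[\rm(a)] $\dist(X,\cA|_\cE)\le C_1\beta(X,\cA)$ for all bounded $X:\cE\to\cH$;
\item[\rm(b)] every $L\in\cA_*$ equals $[x\cdot y]$ for some $x\in\cE$ and $y\in\cH$ with $\|x\|\|y\|\le r\|L\|$.
\end{enumerate}
Then, for every weak* closed subspace $\cS$ of $\cA$ and every bounded $X:\cE\to\cH$,
\[
\dist(X,\cS|_\cE)\le\big(C_1+r(C_1+1)\big)\beta(X,\cS).
\]
\end{lemma}

\begin{proof}
Let $b>\beta(X,\cS)$. Since $\beta(X,\cA)\le\beta(X,\cS)$, there is $h\in\cA$ with $\|X-h|_\cE\|\le C_1b$. Then $\beta(h|_\cE,\cS)\le(C_1+1)b$. Suppose that $L\in\cA_*$ annihilates $\cS$ and $\|L\|\le1$, and write $L=[x\cdot y]$ as in (b). Then $y\perp\cS x$, so $|L(h)|\le r(C_1+1)b$. By duality, $\dist(h,\cS)\le r(C_1+1)b$, and the triangle inequality completes the proof.
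\end{proof}

Put $C=10^{15}$. This exceeds $C_1+r(C_1+1)$ when $C_1=C_0+1$ and $r=1024$.

\begin{theorem}\label{singular}
Let $\cS\subseteq B(\cH)$ be weak* closed, subnormal and pure, and let $\cE$ be closed and of finite codimension. Then $\dist(X,\cS|_\cE)\le C\beta(X,\cS)$ for every bounded $X:\cE\to\cH$.
\end{theorem}

\begin{proof}
In the model of Section \ref{setup}, $\cH$ is nowhere normal and $\cS$ is a weak* closed subspace of $\cA$. Combine Proposition \ref{core}, Corollary \ref{A1} and Lemma \ref{transfer}.
\end{proof}

\begin{corollary}\label{rank}
Let $\cS$ be as in Theorem \ref{singular} and let $X\in B(\cH)$. For $k\ge0$, let $\cR_k$ be the set of operators of rank at most $k$, and let $\beta_k$ be the infimum of $\beta(X|_\cE,\cS)$ over the closed subspaces $\cE$ of codimension at most $k$. Then
\[
\beta_k\le\dist(X,\cS+\cR_k)\le C\beta_k .
\]
The distance from $X$ to the set of compact perturbations of members of $\cS$ lies between $\lim_k\beta_k$ and $C\lim_k\beta_k$.
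\end{corollary}

\begin{proof}
If $S\in\cS$ and $F\in\cR_k$, then $\beta(X|_{\ker F},\cS)\le\|X-S-F\|$. Conversely, if $\cE$ has codimension at most $k$, then $F=(X-S)P_{\cE^\perp}$ lies in $\cR_k$ and $\|X-S-F\|=\|(X-S)|_\cE\|$. So Theorem \ref{singular} gives the upper bound. For the last statement let $k\to\infty$.
\end{proof}

It remains to allow a normal part. For this we quote a theorem of Rosenoer \cite{Ros}: \emph{every abelian von Neumann algebra satisfies \eqref{hyper} with constant $2$.}

\begin{theorem}\label{main}
For every weak* closed subnormal space $\cS\subseteq B(\cH)$ and every $X\in B(\cH)$,
\[
\dist(X,\cS)\le C\beta(X,\cS).
\]
In particular, every subnormal tuple is hyperreflexive with constant at most $C$.
\end{theorem}

\begin{proof}
We verify the hypotheses of Lemma \ref{transfer} with $\cE=\cH$. Let $\Omega_1=\supp\Hp$ and $\Omega_2=\Omega\setminus\Omega_1$, and let $\chi_1,\chi_2$ be their indicator functions. If one of the sets is null, the corresponding summand below is absent. Multiplication by $\chi_2$ annihilates $\Hp$ and leaves $\Hn$ invariant. Therefore
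\[
\cH=\cH_1\oplus\cH_2,\qquad\text{where }\ \cH_1=\Hp\oplus\chi_1\Hn,\quad\cH_2=\chi_2\Hn,
\]
and $\cA=\cA_1\oplus L^\infty(\Omega_2)$, where $\cA_1$ is the algebra of multipliers of $\cH_1$ on $\Omega_1$. The space $\cH_1$ satisfies \eqref{standing} on $\Omega_1$. Its pure part is $\Hp$, so it is nowhere normal.

(a) Let $\beta=\beta(X,\cA)$, and let $X_1,X_2$ be the compressions of $X$ to $\cH_1,\cH_2$. Both subspaces are invariant, so $\|X-(X_1\oplus X_2)\|\le\beta$. Moreover $\beta(X_1,\cA_1)\le\beta$ and $\beta(X_2,L^\infty(\Omega_2))\le\beta$. Proposition \ref{core} and Rosenoer's theorem give $\dist(X,\cA)\le(C_0+1)\beta$.

(b) A functional $L\in\cA_*$ splits as $L_1\oplus L_2$, with $\|L\|=\|L_1\|+\|L_2\|$. By Corollary \ref{A1} and rescaling, $L_1=[x_1\cdot y_1]$ for some $x_1,y_1\in\cH_1$ with $\|x_1\|^2=\|y_1\|^2\le1024\|L_1\|$. The functional $L_2$ is given by a function $f\in L^1(\Omega_2)$. By Lemma \ref{supports} there is $u\in\cH_2$ with support $\Omega_2$. Since $\cH_2$ is closed and stable under $L^\infty(\Omega_2)$, it contains $gu/|u|$ for every $g\in L^2(\Omega_2)$. Hence $f=x_2\cdot y_2$ for some $x_2,y_2\in\cH_2$ with $\|x_2\|^2=\|y_2\|^2=\|L_2\|$. The vectors $x_1+x_2$ and $y_1+y_2$ satisfy (b) with $r=1024$.

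The inequality now follows from Lemma \ref{transfer}.

Finally, consider a subnormal tuple. By Fuglede's theorem its normal extension generates an abelian von Neumann algebra, which we may take to act on a separable space. By Lemma \ref{isometry}, the weak* closed unital algebra $\cS$ generated by the tuple is contained in $\cA$. Thus $\cS$ is subnormal and satisfies \eqref{hyper}. Every $X$ in the weak operator closure of $\cS$ has $\beta(X,\cS)=0$, so $\cS$ is also the weakly closed algebra generated by the tuple.
\end{proof}

\end{document}
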